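\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Area}{Area}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\numberwithin{equation}{section}

\begin{document}

\title[Limit sets of Teichm\"uller geodesics]{Every finite-dimensional continuum is the limit set of a Teichm\"uller geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a space is homeomorphic to the limit set of a Teichm\"uller geodesic ray in the Thurston boundary if and only if it is a finite-dimensional continuum. Up to projective equivalence, every continuum in $\R^d$ occurs on every surface of genus at least $2d+1$, for a ray whose vertical lamination is minimal and filling.

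We also determine the possible dimensions of limit sets on each surface. On a closed surface of genus $g$ there is a ray that accumulates on an entire simplex of measures of dimension $3g-4$, the largest possible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $S$ be an orientable surface of finite type, and let $\xi(S)\ge2$ be the number of curves in a pants decomposition. The \emph{limit set} $\Lambda(r)$ of a Teichm\"uller geodesic ray $r$ is its set of accumulation points in the Thurston boundary $\PML(S)$. It is a \emph{continuum}, that is, a nonempty compact connected metrizable space. If the vertical lamination of $r$ has minimal filling support $\nu$, then $\Lambda(r)$ lies in the simplex $\Delta(\nu)$ of projective classes of measures on $\nu$.

Brock, Leininger, Modami and Rafi \cite[Theorem 1.4]{BLMR} constructed rays for which $\Lambda(r)$ is a cycle in the $1$--skeleton of $\Delta(\nu)$ through all the vertices, of which there can be $3g-3$ in genus $g$. Thus limit sets need not be simply connected. We show that a limit set can have any shape, and that it can fill a simplex of the largest dimension.

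Every continuum in $\R^d$ is similar to one in the cube of the first theorem.

\begin{thm}\label{thm:A}
Let $d\ge1$, let $K\subset(1,\sqrt2)^d$ be a continuum, and let $S$ have genus at least $2d+1$. There are a minimal filling lamination $\nu$ on $S$, with exactly $d+1$ ergodic measures $\bar\nu^1,\dots,\bar\nu^{d+1}$ up to scale, and a Teichm\"uller ray $r$ with vertical lamination supported on $\nu$, such that
\[
\Lambda(r)=\bigl\{[z_1\bar\nu^1+\dots+z_d\bar\nu^d+\bar\nu^{d+1}] : z\in K\bigr\}.
\]
\end{thm}

Every limit set lies in a simplex (Proposition~\ref{prop:upper}), and every finite-dimensional continuum embeds in a Euclidean space by the Menger--N\"obeling theorem. We therefore obtain a complete topological classification.

\begin{cor}
A space is homeomorphic to the limit set of a Teichm\"uller geodesic ray, on some surface, if and only if it is a finite-dimensional continuum.
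\end{cor}

For example, the pseudo-arc and the Sierpi\'nski carpet are limit sets in genus $5$, and all solenoids are limit sets in genus $7$. In particular, limit sets need be neither path connected nor locally connected. If the genus is allowed to depend on $K$, we can prescribe the positions of both the limit set and the vertical measure.

\begin{thm}\label{thm:position}
Let $K$ be a continuum, and $z^0$ a point, in the interior of the standard simplex with $m$ vertices. On every surface of sufficiently large genus there are a minimal filling lamination $\nu$, a projective identification of this simplex with $\Delta(\nu)$, and a Teichm\"uller ray with vertical class $z^0$ and limit set $K$.
\end{thm}

On a fixed surface, a different construction gives the optimal dimension.

\begin{thm}\label{thm:B}
For every $S$ and every $1\le m\le\xi(S)$ there are a minimal filling lamination $\nu$ with exactly $m$ ergodic measures up to scale, and a Teichm\"uller ray $r$ with vertical lamination supported on $\nu$, such that $\Lambda(r)=\Delta(\nu)$. Consequently, the dimensions of limit sets of rays in $\Teich(S)$ are exactly $0,1,\dots,\xi(S)-1$.
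\end{thm}

We do not determine which continua occur on a given surface, nor whether Theorem~\ref{thm:position} extends to continua that meet the boundary of the simplex.

\medskip

Masur \cite{Mas} proved that a ray converges when its vertical foliation is uniquely ergodic or a weighted multicurve, and Lenzhen \cite{Len} found the first rays that do not converge. Intervals were realized for minimal foliations by Leininger, Lenzhen and Rafi \cite{LLR} and by Chaika, Masur and Wolf \cite{CMW}. The case $S=S_{0,5}$, $m=2$ of Theorem~\ref{thm:B} is in \cite{LLR}. Lenzhen, Modami and Rafi \cite{LMR} realized a $(g-1)$--simplex in genus $g$, with a nonminimal foliation. To our knowledge this was the largest known dimension, and no limit set of dimension greater than one was known for a minimal foliation. Mousley \cite{Mou} realized the closure of any path in a triangle as a limit set in the hierarchically hyperbolic boundary of Teichm\"uller space, and asked whether this can happen in the Thurston boundary. Theorem~\ref{thm:A} shows that it can.

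The rays of Theorems~\ref{thm:A} and \ref{thm:position} consist, at all large times, essentially of $g$ nearly homothetic flat tori. A torus of scale $p_i$ has area $p_i^2$, but it contributes to hyperbolic length in proportion to $p_i$. Each ergodic measure is carried by a block of tori. The area $\sum p_i^2$ of a block must converge, but we can move area inside the block forever, and so steer $\sum p_i$. The use of symmetric tori to control limits goes back to \cite{CMW}. Our curves come from Penner's construction \cite{Pen}. Area is exchanged by the slit twist of Cheung and Masur \cite{CM}, and the blocks are kept apart by making the exchange between them summable, as in Masur and Smillie \cite{MS}. The proof of Theorem~\ref{thm:B} combines Masur's estimate for multicurves \cite{Mas} with successive approximation in the style of Gabai \cite[\S9]{Gab}.

\section{Background}\label{sec:background}

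\begin{notation}
We write $f\sim f'$ if $f/f'\to1$, coordinatewise for vectors, and $f\asymp f'$ if $f=O(f')$ and $f'=O(f)$. Hyperbolic length on $X$ is denoted $\ell_X$, extremal length $\Ext_X$, and the Dehn twist in $\gamma$ is $\mathcal D_\gamma$.
\end{notation}

\subsection{Laminations and quadratic differentials}
We identify measured foliations with measured laminations. For any lamination $\nu$ carrying a measure, $\Delta(\nu)$ is a simplex whose vertices are the ergodic measures, and there are at most $\xi(S)$ of them; see \cite[\S1]{BLMR} and the references there. A measured lamination has minimal filling support $\nu$ exactly when it has positive intersection number with every curve. In that case every measured lamination having zero intersection with it is supported on $\nu$.

If the curves $\gamma_l$ are disjoint and $n_l\ge0$, then for all curves $\beta,\delta$,
\begin{equation}\label{eq:twist}
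i\Bigl(\prod_l\mathcal D_{\gamma_l}^{n_l}(\beta),\delta\Bigr)=\sum_l n_l\,i(\beta,\gamma_l)\,i(\gamma_l,\delta)+O(1),
\end{equation}
with error independent of the $n_l$ \cite[Expos\'e 4, Appendix]{FLP}.

By Gardiner and Masur \cite{GM}, each filling pair $(\lambda,\eta)$ is the pair of vertical and horizontal laminations of a unique quadratic differential, which depends continuously on the pair. The Riemann surfaces underlying $(e^{2t}\lambda,\eta)$, $t\ge0$, form a Teichm\"uller ray with vertical lamination $\lambda$.

\subsection{Some hyperbolic geometry}\label{sec:hyp}
Holomorphic maps do not increase hyperbolic length. We use this in two situations.

First, suppose that $X$ contains a flat cylinder of width $W$ and modulus $M$. Its core has hyperbolic length at most $\pi/M$. At distance $v$ from its boundary, the density of the hyperbolic metric with respect to the flat one is at most $\pi/(W\sin(\pi v/W))$. Hence a segment crossing the cylinder orthogonally, with two ends of fixed length removed, has hyperbolic length at most $2\log W+O(1)$ as $W\to\infty$. Second, the density is at most $2/v$ at the center of an immersed Euclidean disk of radius $v$.

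The \emph{collar} of a simple closed geodesic $\alpha$ of length $\ell$ is its neighborhood of radius $w$, where $\sinh w=1/\sinh(\ell/2)$. Collars are embedded, and disjoint geodesics have disjoint collars \cite[\S4.1]{Bus}. The collar has modulus $\pi/\ell-O(1)$, so $\ell_X(\alpha)\sim\pi\Ext_X(\alpha)$ when $\ell_X(\alpha)\to0$.

\begin{lem}\label{lem:collar}
Put $\omega=-2\log\sinh(\ell/2)$. Let $\kappa_1,\kappa_2$ be geodesics in $\mathbb H^2$ crossing a lift $\tilde\alpha$ of $\alpha$, and let $d_j$ be the length of the part of $\kappa_j$ within distance $w$ of $\tilde\alpha$. Then $d_j\ge\omega$. If $\kappa_1$ crosses $k$ translates of $\kappa_2$ under the stabilizer of $\tilde\alpha$, then
\[
d_1+d_2\ge2\omega+(k-1)\ell .
\]
\end{lem}

\begin{proof}
Suppose $\kappa_j$ meets $\tilde\alpha$ at angle $\theta$, and its orthogonal projection to $\tilde\alpha$ has length $D_j$. Then $\sinh(d_j/2)=\sinh w/\sin\theta=\sinh w\cosh(D_j/2)$, so $d_j\ge\omega+D_j$. Geodesics that cross have overlapping projections, so $k\le(D_1+D_2)/\ell+1$.
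\end{proof}

\subsection{The Thurston compactification}
A sequence $X_n$ converges to $[\mu]\in\PML(S)$ when $s_n\ell_{X_n}(\delta)\to i(\mu,\delta)$ for all curves $\delta$ and some scalars $s_n\to0$. In that case $i(\mu,\lambda)\le\liminf s_n\ell_{X_n}(\lambda)$ for all $\lambda\in\ML(S)$ \cite[Expos\'e 8]{FLP}. The following is well known, at least in the minimal case \cite{Mas,CMW}.

\begin{prop}\label{prop:upper}
The limit set of any ray is a continuum contained in $\Delta(\nu)$ for some lamination $\nu$. If the vertical lamination is minimal and filling, $\nu$ is its support.
\end{prop}

\begin{proof}
The set $\Lambda(r)$ is the nested intersection of the closures of $r([t,\infty))$, so it is a continuum. Let $\lambda$ be the vertical lamination and let $[\mu]\in\Lambda(r)$. Since $\Ext_{r(t)}(\lambda)\to0$ and $\ell^2\le2\pi|\chi(S)|\Ext$, we have $i(\mu,\lambda)=0$.

A curve $\delta$ with $i(\delta,\lambda)=0$ is homotopic into a thin neighborhood of the union of the vertical saddle connections. Scale the flat metrics so that vertical lengths are constant in $t$. A fixed such neighborhood then embeds isometrically in every $r(t)$. Thus $\ell_{r(t)}(\delta)$ is bounded, and $i(\mu,\delta)=0$. It follows that $\mu$ is supported on the union $\nu$ of the support of $\lambda$ and the boundaries of the subsurfaces filled by its nonclosed components.
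\end{proof}

\section{Sequences of curves}\label{sec:sequences}

In this section and the next three, $S$ has genus $g\ge2$. We fix a partition of $\{1,\dots,g\}$ into intervals $I_1,\dots,I_m$, called \emph{blocks}, and a continuum $\Omega\subset(0,\infty)^g$ on which each function
\[
A_k(p)=\sum_{i\in I_k}p_i^2
\]
has a constant value $A_k$. From these data we construct a ray, whose limit set is computed in Theorem~\ref{thm:main}.

\subsection{Parallelogram decompositions}
Start with the Lickorish curves
\[
\alpha_1,\dots,\alpha_g,\qquad\beta_1,\dots,\beta_g,\qquad\gamma_1,\dots,\gamma_{g-1}.
\]
Here $\alpha_i$ crosses $\beta_i$ once, $\gamma_j$ crosses each of $\beta_j,\beta_{j+1}$ once, and there are no other crossings. For each puncture add a further curve $\gamma_j$ parallel to $\alpha_1$, so that each annulus between consecutive parallel curves contains one puncture. Call the resulting system $\C$, and write $\kappa\pitchfork\kappa'$ when two of its curves cross. The graph on $\C$ defined by this relation is a tree. The union $\Gamma$ of the curves cuts $S$ into disks with at most one puncture.

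Let $\bar S$ be $S$ with the punctures filled in. The cell decomposition of $\bar S$ dual to $\Gamma$ has one quadrilateral for each crossing, and its vertex set $\Sigma$ contains the punctures. An edge has \emph{type} $\kappa$ if it crosses $\kappa$. Given positive vectors $x,y\in\R^\C$, put
\[
u_\kappa=(x_\kappa,y_\kappa)\quad\text{for }\kappa=\alpha_i,\gamma_j,\qquad u_\kappa=(x_\kappa,-y_\kappa)\quad\text{for }\kappa=\beta_i.
\]
Since the graph is a tree, we can orient the curves so that all crossings with the $\beta_i$ have the same sign. Realize each quadrilateral as a parallelogram whose sides of type $\kappa$ are translates of $u_\kappa$. These glue to a translation surface $q(x,y)$.

Its vertical lamination $\lambda(x)$ depends only on $x$, and its horizontal lamination $\eta(y)$ only on $y$. The curves of $\C$, drawn through the midpoints of the edges, are transverse to both foliations. Hence
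\begin{equation}\label{eq:int}
i(\kappa,\lambda(x))=\sum_{\kappa'\pitchfork\kappa}x_{\kappa'},\qquad
i(\kappa,\eta(y))=\sum_{\kappa'\pitchfork\kappa}y_{\kappa'},
\end{equation}
while $i(\lambda(x),\eta(y))$ is the area $\sum_\kappa\sum_{\kappa'\pitchfork\kappa}x_\kappa y_{\kappa'}$. If $y$ is integral, $\eta(y)$ is the multicurve obtained by resolving the crossings among $y_\kappa$ parallel copies of each $\kappa$. Therefore, for every hyperbolic metric $X$,
\begin{equation}\label{eq:resolve}
\ell_X(\eta(y))\le\sum_\kappa y_\kappa\,\ell_X(\kappa).
\end{equation}

The parallelograms along $\kappa$ form an annulus $R_\kappa$. Its universal cover is the strip between a polygonal line $L$ and $L+u_\kappa$. The segments of $L$ are the vectors $u_{\kappa'}$ with $\kappa'\pitchfork\kappa$, and $L$ is periodic under their sum $z_\kappa$. In particular, $R_{\alpha_i}$ is a flat cylinder with circumference $|u_{\beta_i}|$.

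If $u_\kappa-z_\kappa$ lies in the same open quadrant as $u_\kappa$, we can tile the same strip using $u_\kappa-z_\kappa$ in place of $u_\kappa$. We call this the \emph{move} on $\kappa$. It leaves the flat surface unchanged, replaces $\C$ by its image under a Dehn twist in $\kappa$, and changes only the following two weights:
\[
x_\kappa\mapsto x_\kappa-\sum_{\kappa'\pitchfork\kappa}x_{\kappa'},\qquad y_\kappa\mapsto y_\kappa+\sum_{\kappa'\pitchfork\kappa}y_{\kappa'}.
\]

\subsection{The sequence of moves}
We perform moves in stages $n=n_0,n_0+1,\dots$. At stage $n$ we first move each $\alpha_i$ a number $e_{n,i}\ge1$ of times, to be chosen below. We also move each $\gamma_j$ once, with one exception: if $\gamma_j$ crosses curves $\beta_j,\beta_{j+1}$ from different blocks, we move it only when $n$ is a perfect square. Finally, we move each $\beta_i$ once. Let $\C_n$ be the system at the start of stage $n$, and $\C_n'$ the system just before the moves on the $\beta_i$.

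Let $E_n$ and $D_n$ be the diagonal matrices recording the numbers of moves on the $\alpha_i$ and the $\gamma_j$, and put $J_{ij}=i(\beta_i,\gamma_j)$. Write $(a_n,b_n,c_n)$ for the $y$--weights of the $\alpha$, $\beta$ and $\gamma$ curves of $\C_n$, and $(a_n^*,b_n^*,c_n^*)$ for their $x$--weights. Then
\begin{equation}\label{eq:moves}
\begin{aligned}
a_{n+1}&=a_n+E_nb_n,& a^*_{n+1}&=a^*_n-E_nb^*_n,\\
c_{n+1}&=c_n+D_nJ^Tb_n,& c^*_{n+1}&=c^*_n-D_nJ^Tb^*_n,\\
b_{n+1}&=b_n+a_{n+1}+Jc_{n+1},\qquad& b^*_{n+1}&=b^*_n-a^*_{n+1}-Jc^*_{n+1}.
\end{aligned}
\end{equation}
The weights of $\C_n'$ are $(a_{n+1},b_n,c_{n+1})$ and $(a^*_{n+1},b^*_n,c^*_{n+1})$. Taking second differences shows that both $b_n$ and $b_n^*$ solve
\begin{equation}\label{eq:rec}
f_{n+1}+f_{n-1}=V_nf_n,\qquad V_n=2I+E_n+JD_nJ^T,
\end{equation}
for $n>n_0$. The matrix $V_n$ is symmetric. Computing the area in $\C_n'$ gives
\begin{equation}\label{eq:wronskian}
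i(\lambda(x),\eta(y))=b_n^*\cdot b_{n+1}-b^*_{n+1}\cdot b_n.
\end{equation}

\subsection{The choice of twisting}
Choose a sequence $p_n$ in the convex hull of $\Omega$ whose accumulation set is $\Omega$, and with
\begin{equation}\label{eq:slow}
|p_{n+1}-p_n|=o(1/n).
\end{equation}
To do so, take for each $j$ a polygonal loop, based at a fixed point of $\Omega$, whose vertices form a $1/j$--dense subset of $\Omega$ and whose edges are shorter than $1/j$. Such loops exist because $\Omega$ is compact and connected. Traverse them in turn with speed tending to zero, and let $p_n$ be the position at time $\log n$. Note that $p_{n,i}\asymp1$ and $A_k(p_n)\to A_k$. Put $N_n=(n-1)!$.

\begin{lem}\label{lem:growth}
For $n_0$ large there are a positive vector $y$ and positive integers $e_{n,i}=n+O(1)$ such that $b_{n,i}=N_np_{n,i}(1+O(1/n))$.
\end{lem}

\begin{proof}
Take $b_{n_0}=N_{n_0}p_{n_0}$, with $a_{n_0}+Jc_{n_0}\le b_{n_0}$. The inequality $a_n+Jc_n\le b_n$ persists by \eqref{eq:moves}. Suppose that $1\le b_{n,i}/(N_np_{n,i})\le2$ for all $i$. Then $b_{n+1,i}=e_{n,i}b_{n,i}+O(N_n)$, where the last term does not depend on $E_n$. Let $e_{n,i}$ be the least integer for which $b_{n+1,i}\ge N_{n+1}p_{n+1,i}$. For $n_0$ large it is positive, and
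\[
0\le b_{n+1,i}-N_{n+1}p_{n+1,i}<b_{n,i}=O(N_{n+1}/n),
\]
so the induction continues. Finally, $e_{n,i}=b_{n+1,i}/b_{n,i}+O(1)=n+O(1)$ by \eqref{eq:slow}.
\end{proof}

We fix these $e_{n,i}$ and this $y$ from now on. Implicit constants may depend on these choices, but not on $n$.

\section{Measures supported on the lamination}\label{sec:measures}

\subsection{The lamination}
Call $x$ \emph{admissible} if it is positive and stays positive under all the moves.

\begin{lem}\label{lem:minimal}
Admissible vectors exist. If $x$ is admissible, its weights tend to zero under the moves, and the support $\nu$ of $\lambda(x)$ is minimal and filling. Every nonzero measure on $\nu$ is $\lambda(x')$ for an admissible $x'$.
\end{lem}

\begin{proof}
The inverse of a move preserves the nonnegative orthant. By compactness there is therefore a nonzero $x$ that stays nonnegative under all the moves. Its weights are nonincreasing and never all vanish, so one of them is always positive. If $x_{\kappa'}$ is always positive and $\kappa\pitchfork\kappa'$, then so is $x_\kappa$, because $\kappa$ is moved infinitely often and $x_\kappa\ge x_{\kappa'}$ just before each such move. Hence $x$ is admissible.

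All the $y$--weights tend to infinity and the area is constant, so the $x$--weights tend to zero. A vertical segment issuing from $\Sigma$ enters a parallelogram at its top or bottom corner. It stays in that parallelogram for a length at least the smaller of the two $y$--weights. Thus there are no vertical saddle connections. The vertical foliation is then minimal \cite{Kea}, and it has positive intersection with every curve.

A nonzero measure $\mu$ on $\nu$ is a transverse measure of full support for this oriented foliation, and defines a class in $H^1(\bar S,\Sigma;\R)$. The group $H_1(\bar S,\Sigma)$ is dual to $H_1(\bar S\setminus\Sigma)=H_1(\Gamma)$, which has basis $\C$ because the crossing graph is a tree. So all edges of type $\kappa$ are homologous, and have the same $\mu$--measure $x'_\kappa>0$. This gives $\mu=\lambda(x')$. Under a move, the homology classes of the edges change by the same rule as the vectors $u_\kappa$. The new weights of $x'$ are therefore the measures of the new edges, and are positive.
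\end{proof}

Fix one such $\nu$. A \emph{test curve} is a multicurve $\delta=\eta(y')$, where $y'$ is a positive integer vector. We denote its weights in $\C_n$ by $(a_n',b_n',c_n')$.

\begin{lem}\label{lem:test}
The sequences $b'$ of test curves span the space of solutions of \eqref{eq:rec}. A measure on $\nu$ is determined by its intersection numbers with test curves.
\end{lem}

\begin{proof}
By \eqref{eq:moves}, the map $y'\mapsto(b'_{n_0},b'_{n_0+1})$ is a linear surjection onto $\R^{2g}$. This gives the first claim. By \eqref{eq:wronskian}, the intersection numbers of $\lambda(x)$ with test curves then determine $b^*$. Since $a_n^*,c_n^*\to0$, they determine $x$ by \eqref{eq:moves}.
\end{proof}

\subsection{Averaging within blocks}
Let $Q(p)$ be the $g\times g$ matrix with $Q_{ij}=p_j/p_i$ when $i,j$ are consecutive and in the same block, all other off-diagonal entries zero, and zero row sums. Define
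\[
(P_n)_{ij}=(V_n)_{ij}\,b_{n,j}/b_{n+1,i}.
\]
By \eqref{eq:rec} and Lemma~\ref{lem:growth}, the row sums of $P_n$ are $1+O(n^{-2})$. Its off-diagonal entries within a block are $Q(p_n)_{ij}/n+O(n^{-2})$. The entries between blocks are $O(1/n)$, and vanish unless $n$ is a square. Therefore, in the operator norm associated with the sup norm,
\begin{equation}\label{eq:summable}
\sum_n\bigl\|P_n-I-Q(p_n)/n\bigr\|<\infty .
\end{equation}
For large $n$ and $l>n$, the product
\[
T_{n,l}=\Bigl(I+\frac{Q(p_{l-1})}{l-1}\Bigr)\cdots\Bigl(I+\frac{Q(p_n)}{n}\Bigr)
\]
is a block diagonal stochastic matrix. Let $\Pi(p)$ be the block diagonal matrix with entries $\Pi_{ij}=p_j^2/A_k(p)$ for $i,j\in I_k$.

\begin{lem}\label{lem:average}
$\displaystyle\lim_{n\to\infty}\limsup_{l\to\infty}\|T_{n,l}-\Pi(p_n)\|=0$.
\end{lem}

\begin{proof}
We have $p_i^2Q_{ij}=p_j^2Q_{ji}$. So on each block $Q(p)$ generates an irreducible Markov chain with stationary distribution proportional to $(p_i^2)$. Hence $e^{\tau Q(p)}\to\Pi(p)$ as $\tau\to\infty$, uniformly for $p$ in compact sets.

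Fix $\tau$ and put $n'=\lceil e^\tau n\rceil$. By \eqref{eq:slow}, $p_l=p_n+o(1)$ for $n\le l\le n'$, so $T_{n,n'}=e^{\tau Q(p_n)}+o(1)$. For $l>n'$, the matrix $T_{n',l}$ has norm one and $T_{n',l}\Pi(p_n)=\Pi(p_n)$. Thus
\[
\|T_{n,l}-\Pi(p_n)\|\le\|e^{\tau Q(p_n)}-\Pi(p_n)\|+o(1).
\]
Now let $\tau\to\infty$.
\end{proof}

\begin{lem}\label{lem:ratios}
For every solution $f$ of \eqref{eq:rec} and every $i\in I_k$, the ratio $f_{n,i}/b_{n,i}$ converges to a number $L_k(f)$ that does not depend on $i$. The functionals $L_1,\dots,L_m$ are linearly independent.
\end{lem}

\begin{proof}
The ratios $\phi_{n,i}=f_{n,i}/b_{n,i}$ satisfy $\phi_{n+1}=P_n\phi_n+O(n^{-2}\|\phi_{n-1}\|)$. By \eqref{eq:summable}, the quantity $M_n=\max(\|\phi_{n-1}\|,\|\phi_n\|)$ satisfies $M_{n+1}\le(1+\epsilon_n)M_n$, where $\epsilon_n$ is summable and independent of $f$. So $\phi$ is bounded, and
\[
\phi_l=T_{n,l}\phi_n+o(1)M_n\qquad(n\to\infty),
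\]
uniformly in $l>n$ and in $f$. By Lemma~\ref{lem:average}, for large $n$ all sufficiently late $\phi_l$ are close to $\Pi(p_n)\phi_n$, which is constant on blocks. This proves convergence.

We may prescribe both $\phi_{n-1}$ and $\phi_n$ to be the indicator vector of $I_k$, which is fixed by $T_{n,l}$. For large $n$, the vector $(L_1(f),\dots,L_m(f))$ is then close to the $k$th basis vector. This proves independence.
\end{proof}

\subsection{Ergodic measures}
Let $\alpha_{n,i}$ denote the curve $\alpha_i$ of $\C_n$. For an admissible $x$, put $w_{n,i}=b^*_{n,i}b_{n+1,i}$, and regard $w_n$ as a row vector.

\begin{thm}\label{thm:ergodic}
For $i\in I_k$, the weighted curves $\alpha_{n,i}/b_{n,i}$ converge to a measure $\bar\nu^k$ on $\nu$ that does not depend on $i$. Up to scale, $\bar\nu^1,\dots,\bar\nu^m$ are the distinct ergodic measures on $\nu$. If $\lambda(x)=\sum_kt_k\bar\nu^k$, then $\sum_{i\in I_k}w_{n,i}\to t_k$.
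\end{thm}

\begin{proof}
By \eqref{eq:int}, $\alpha_{n,i}/b_{n,i}$ has intersection number $1$ with $\eta(y)$, and its intersection number with a fixed measure on $\nu$ tends to zero. So the sequence is bounded in $\ML(S)$, and its accumulation points are nonzero measures on $\nu$. Its intersection number with a test curve $\delta$ is $b'_{n,i}/b_{n,i}$, which tends to $L_k(b')$. By Lemma~\ref{lem:test} the limit $\bar\nu^k$ exists, and
\begin{equation}\label{eq:testlimit}
b'_{n,i}\sim N_np_{n,i}\,i(\bar\nu^k,\delta)\qquad(i\in I_k).
\end{equation}
The $\bar\nu^k$ are linearly independent by Lemmas~\ref{lem:test} and \ref{lem:ratios}.

Let $\lambda(x)$ be any nonzero measure on $\nu$. In \eqref{eq:wronskian} the second term is negligible compared with the first, since $b^*_{n+1}\le b^*_n$ and $b_n=o(b_{n+1})$. Thus $w_n$ is bounded, and the same formula for $\delta$ gives
\[
i(\lambda(x),\delta)=\sum_k\Bigl(\sum_{i\in I_k}w_{n,i}\Bigr)i(\bar\nu^k,\delta)+o(1).
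\]
By independence the inner sums converge. By Lemma~\ref{lem:test}, their limits express $\lambda(x)$ as a nonnegative combination of the $\bar\nu^k$. So the $\bar\nu^k$ span the extreme rays of the cone of measures.
\end{proof}

From now on, $x$ is the admissible vector with
\[
\lambda(x)=\sum_kA_k\bar\nu^k .
\]
The next proposition is what makes the $g$ tori nearly homothetic.

\begin{prop}\label{prop:sync}
We have $b^*_{n,i}\sim p_{n,i}/N_{n+1}$. Moreover,
\begin{gather*}
a_{n,i}\sim p_{n,i}N_n,\qquad a^*_{n,i}\sim p_{n,i}/N_n,\\
c_n=O(N_{n-1}),\qquad c_n^*=O(1/N_{n+1}).
\end{gather*}
\end{prop}

\begin{proof}
Multiply the $j$th coordinate of \eqref{eq:rec} for $b^*$ by $b_{n,j}$. Since $V_n$ is symmetric and $w_n$ is bounded, we get $w_{n-1}=w_nP_n+O(n^{-2})$. By \eqref{eq:summable},
\[
w_{n-1}=w_{l-1}T_{n,l}+o(1)
\]
uniformly in $l>n$. Let $l\to\infty$ and use Lemma~\ref{lem:average} and Theorem~\ref{thm:ergodic}. For $i\in I_k$ this gives
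\[
w_{n-1,i}=A_k\,p_{n,i}^2/A_k(p_n)+o(1)=p_{n,i}^2+o(1),
\]
which proves the first claim. The others follow from \eqref{eq:moves} and Lemma~\ref{lem:growth}, using $a_n+Jc_n\le b_n$ and $a^*_{n+1}+Jc^*_{n+1}\le b_n^*$.
\end{proof}

\section{Lengths along the Teichm\"uller geodesic}\label{sec:lengths}

Let $r(t)$ be the Riemann surface underlying $q(e^{2t}x,y)$. We estimate hyperbolic lengths $\ell=\ell_{r(t)}$ along an arbitrary sequence of times $t\to\infty$. After passing to a subsequence, we may write $e^{2t}=\sigma N_n^2$, where $n\to\infty$ and one of the following holds.

\smallskip
\noindent\textbf{Case 1.} $\sigma\to\infty$ and $\sigma\le n$.

\noindent\textbf{Case 2.} $\sigma\ge n$ and $\sigma/n^2\to0$.

\noindent\textbf{Case 3.} $\sigma/n^2\to\sigma_0\in(0,\infty)$.
\smallskip

\noindent Indeed, choose $n$ so that $1\le\sigma<n^2$. If $\sigma$ stays bounded, replacing $n$ by $n-1$ leads to Case 3.

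We work with the system $\C_n$ in Case 1, and with $\C_n'$ in Cases 2 and 3. We denote its curves simply by $\alpha_i,\beta_i,\gamma_j$. Divide all flat lengths by $N_n$. By Lemma~\ref{lem:growth} and Proposition~\ref{prop:sync}, in Case 1 we have
\begin{equation}\label{eq:case1}
u_{\alpha_i}\sim p_{n,i}(\sigma,1),\quad u_{\beta_i}\sim p_{n,i}\bigl(\tfrac\sigma n,-1\bigr),\quad u_{\gamma_j}=\bigl(O(\tfrac\sigma n),O(\tfrac1n)\bigr),
\end{equation}
and in Cases 2 and 3 we have
\begin{equation}\label{eq:case2}
u_{\alpha_i}\sim p_{n,i}\bigl(\tfrac\sigma n,n\bigr),\quad u_{\beta_i}\sim p_{n,i}\bigl(\tfrac\sigma n,-1\bigr),\quad u_{\gamma_j}=\bigl(O(\tfrac\sigma{n^2}),O(1)\bigr).
\end{equation}

\subsection{The thin cases}
Put $\rho=\sigma$ in Case 1 and $\rho=n^2/\sigma$ in Case 2, so that $\rho\to\infty$ and $\rho\le n$. Put $M=\rho/(1+\rho^2/n^2)$, which lies in $[\rho/2,\rho]$.

\begin{lem}\label{lem:thin}
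In Cases 1 and 2, $\ell(\alpha_i)\sim\pi/M$ and $\ell(\beta_i)\le2\log\rho+O(1)$.
\end{lem}

\begin{proof}
In Case 2, rescale by $n/\sigma$ and exchange the two coordinates. Up to signs, \eqref{eq:case2} becomes \eqref{eq:case1} with $\rho$ in place of $\sigma$. We may therefore treat the two cases together. The cylinder $R_{\alpha_i}$ has circumference $|u_{\beta_i}|\asymp1$, area $\sim p_{n,i}^2\rho$, width $\asymp\rho$, and modulus $\sim M$. Hence $\ell(\alpha_i)\le(1+o(1))\pi/M$.

For the reverse inequality we use a metric of the kind employed by Kerckhoff \cite{Ker}. Let $h$ be the part of the core of $R_{\beta_i}$ outside $R_{\alpha_i}$; it has length $O(1)$. Let $U$ be the $|u_{\beta_i}|$--neighborhood of $R_{\alpha_i}\cup h$. A loop homotopic to $\alpha_i$ has holonomy $u_{\beta_i}$ and meets the core of $R_{\beta_i}$. So whether or not it leaves $U$, it has flat length at least $|u_{\beta_i}|$ inside $U$. The set $U\setminus R_{\alpha_i}$ lies in a ball of radius $O(1)$, which has area $O(1)$ because the cone angles are bounded in number and size. The flat metric restricted to $U$ now gives
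\[
\Ext(\alpha_i)\ge\frac{|u_{\beta_i}|^2}{\Area(R_{\alpha_i})+O(1)}\sim\frac1M,
\]
and the first claim follows from \S\ref{sec:hyp}.

The universal cover of $R_{\beta_i}$ is the strip between $L$ and $L+u_{\beta_i}$, and its core is $L+u_{\beta_i}/2$. By \eqref{eq:case1}, the height of $L$ varies by $o(1)$ over any horizontal interval of bounded length. So the core stays at distance at least $p_{n,i}/3$ from both sides of the strip, and the hyperbolic density along it is $O(1)$.

The core crosses $R_{\alpha_i}$ at an angle bounded away from zero. Its part outside $R_{\alpha_i}$ or within distance $1$ of $\partial R_{\alpha_i}$ therefore has flat length $O(1)$, and so hyperbolic length $O(1)$. Homotope the remaining part to a path that runs orthogonally to the middle of $R_{\alpha_i}$, along the middle circle for a distance $O(\rho)$, and orthogonally out again. By \S\ref{sec:hyp}, the orthogonal pieces contribute at most $2\log\rho+O(1)$. The middle piece, where the density is $O(1/\rho)$, contributes $O(1)$.
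\end{proof}

\subsection{The thick case}
In Case 3, let $Z$ be the torus $\R^2/(\sigma_0\mathbb Z\times\mathbb Z)$ punctured at the origin. Let $\ell_0$ be the hyperbolic length of the horizontal curve on $Z$.

\begin{lem}\label{lem:thick}
In Case 3, $\ell(\alpha_i)\to\ell_0$ and $\ell(\beta_i)=O(1)$ for every $i$.
\end{lem}

\begin{proof}
Rescale by $1/(np_{n,i})$. Then $u_{\alpha_i}\to(\sigma_0,1)$, $u_{\beta_i}\to(\sigma_0,0)$, and all $u_{\gamma_j}\to0$. Let $H$ be the union of the interior of $R_{\beta_i}$ and the open edge of type $\alpha_i$. It is the flat torus $\R^2/\langle z_{\beta_i},u_{\beta_i}\rangle$ minus a slit, formed by the edges of type $\gamma_j$, whose length tends to zero.

Thus every compact subsurface of $Z$ eventually embeds in $H$, by maps whose dilatation tends to $1$. The hyperbolic metrics on an exhaustion of $Z$ converge to that of $Z$, and a quasiconformal map changes lengths by a factor at most its dilatation \cite{Wol}. So $\limsup\ell_H(\kappa)\le\ell_Z(\kappa)$ for each simple closed curve $\kappa$.

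The cover of $r(t)$ corresponding to $\pi_1(H)$ is a torus with one funnel. It embeds conformally, by a homotopy equivalence, in a once-punctured torus $Z'$. Hence
\[
\ell_{Z'}(\kappa)\le\ell(\kappa)\le\ell_H(\kappa).
\]
In particular $\alpha_i$ and $\beta_i$ have bounded length on $Z'$, so $Z'$ stays in a compact part of its Teichm\"uller space. Any limit $Z''$ satisfies $\ell_{Z''}(\kappa)\le\ell_Z(\kappa)$ for all $\kappa$. McShane's identity $\sum_\kappa(1+\exp\ell_Z(\kappa))^{-1}=1/2$ holds on every once-punctured torus \cite{McS}, and forces equality for all $\kappa$. Therefore $\ell(\kappa)\to\ell_Z(\kappa)$.
\end{proof}

\subsection{Lengths of test curves}
Define $\Theta=2\log\rho$ in Case 1, $\Theta=2\log\rho+\pi n/M$ in Case 2, and $\Theta=n\ell_0$ in Case 3. In each case $\Theta\to\infty$, and $\Theta$ does not depend on $i$ or on a test curve.

\begin{prop}\label{prop:length}
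For every test curve $\delta$,
\[
\ell(\delta)\sim\Theta N_n\sum_{k=1}^m\Bigl(\sum_{i\in I_k}p_{n,i}\Bigr)i(\bar\nu^k,\delta).
\]
\end{prop}

\begin{proof}
By \eqref{eq:testlimit} we must show that $\ell(\delta)\sim\Theta\sum_ib'_{n,i}$. Note that $b'_{n,i}\asymp N_n$. In the system we are using, the weight of $\delta$ on $\beta_i$ is $b'_{n,i}$. By \eqref{eq:moves}, its weight on $\alpha_i$ is $a'_{n,i}\le b'_{n,i}$ in Case 1, and is $a'_{n+1,i}=(n+O(1))b'_{n,i}$ in Cases 2 and 3. Since initially $y'\le Cy$ for some $C$, every weight of $y'$ is at most $C$ times the corresponding weight of $y$.

\smallskip
\noindent\textbf{Upper bound.} We apply \eqref{eq:resolve}. By Lemmas~\ref{lem:thin} and \ref{lem:thick}, the $\alpha_i$ and $\beta_i$ together contribute at most $(1+o(1))\Theta\sum_ib'_{n,i}$. It remains to show that each $\gamma=\gamma_j$ contributes $o(\Theta N_n)$.

The annulus $R_\gamma$ is foliated by the loops $L+\theta u_\gamma$, $0<\theta<1$. Average their hyperbolic lengths and apply the Cauchy--Schwarz inequality. This gives
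\[
\ell(\gamma)\le\sum_{\beta_i\pitchfork\gamma}|u_{\beta_i}|\Bigl(\frac{2\pi|\chi(S)|}{\Area(R_\gamma\cap R_{\beta_i})}\Bigr)^{1/2}.
\]
Let $v$ be the vertical component of $u_\gamma$ in the scale of \eqref{eq:case1} and \eqref{eq:case2}. Each area above is at least a constant times $v\sigma/n$, and the weight of $\delta$ on $\gamma$ is $O(N_nv)$. So the contribution of $\gamma$ is
\[
O\bigl(N_n\max_i|u_{\beta_i}|\sqrt{vn/\sigma}\bigr).
\]
In Case 1 this is $O(N_n/\sqrt\sigma)$. In Cases 2 and 3 it is $O(N_n\sqrt{\sigma/n})$, which is $O(N_n\sqrt\Theta)$ because $\sigma/n=O(\Theta)$. In all cases it is $o(\Theta N_n)$.

\smallskip
\noindent\textbf{Lower bound.} The geodesic representative of $\delta$ crosses the collar of $\alpha_i$ in $b'_{n,i}$ arcs, and these collars are disjoint. It suffices to show that each arc has length at least $(1-o(1))\Theta$. We use Lemma~\ref{lem:collar}. There $\omega=2\log\rho+O(1)$ in Cases 1 and 2, and $\omega=O(1)$ in Case 3. This settles Case 1.

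In Cases 2 and 3, realize $\delta$ by horizontal leaves of $q(x,y')$. Each passage through $R_{\alpha_i}$ crosses the core of $R_{\beta_i}$ at least $a'_{n+1,i}/b'_{n,i}-1=n-O(1)$ times. All crossings of $\delta$ with $\alpha_i$ have the same sign, as do all crossings with $\beta_i$. The curves are thus in minimal position, and the corresponding lifts of their geodesic representatives also cross. By Lemma~\ref{lem:collar}, each arc has length at least
\[
2\omega+(n-O(1))\ell(\alpha_i)-\ell(\beta_i).
\]
By Lemmas~\ref{lem:thin} and \ref{lem:thick}, this is at least $(1-o(1))\Theta$.
\end{proof}

\section{Limit sets of Teichm\"uller geodesics}\label{sec:limits}

\begin{thm}\label{thm:main}
The ray $r$ has vertical lamination $\sum_kA_k\bar\nu^k$, and
\[
\Lambda(r)=\Bigl\{\Bigl[\sum_{k=1}^m\Bigl(\sum_{i\in I_k}p_i\Bigr)\bar\nu^k\Bigr]:p\in\Omega\Bigr\}.
\]
\end{thm}

\begin{proof}
Suppose that $r(t)\to[\mu]$ along a sequence of times. By Proposition~\ref{prop:upper}, $\mu$ is a measure on $\nu$. Pass to a subsequence on which one of the three cases holds and $p_n\to p\in\Omega$. By Proposition~\ref{prop:length}, the intersection numbers of $\mu$ with test curves are proportional to those of $\sum_k(\sum_{i\in I_k}p_i)\bar\nu^k$. The two measures are then proportional by Lemma~\ref{lem:test}.

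Conversely, given $p\in\Omega$, choose indices $n$ along which $p_n\to p$, and take the times with $e^{2t}=nN_n^2$. The same argument identifies every accumulation point of this sequence with the class associated with $p$.
\end{proof}

For $s\ge2$, consider the unit vectors
\[
\Bigl(\cos\theta,\frac{\sin\theta}{\sqrt{s-1}},\dots,\frac{\sin\theta}{\sqrt{s-1}}\Bigr)\in(0,\infty)^s,\qquad 0<\theta<\arctan\sqrt{s-1}.
\]
Their coordinate sum increases from $1$ to $\sqrt s$. So there is a continuous map $\psi_s\colon(1,\sqrt s)\to(0,\infty)^s$ such that $\psi_s(z)$ has Euclidean norm $1$ and coordinate sum $z$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $d$ blocks of size $2$ and a last block of size $g-2d$. For $z\in K$, let $p(z)$ equal $\psi_2(z_k)$ on the $k$th block for $k\le d$, and let all its coordinates in the last block be $1/(g-2d)$. Apply Theorems~\ref{thm:ergodic} and \ref{thm:main} with $\Omega=p(K)$.
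\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:position}]
Choose $C$, and then an integer $s$, so that
\[
1<Cz_k/\sqrt{z^0_k}<\sqrt s\qquad\text{for all }z\in K\text{ and all }k.
\]
If $g\ge ms$, choose $m$ blocks of sizes $s_k\ge s$. Let $p(z)$ equal $\sqrt{z_k^0}\,\psi_{s_k}\bigl(Cz_k/\sqrt{z_k^0}\bigr)$ on the $k$th block. Then $A_k=z_k^0$, and the coordinate sum on the $k$th block is $Cz_k$. Apply Theorems~\ref{thm:ergodic} and \ref{thm:main} with $\Omega=p(K)$, using the identification $z\mapsto[\sum_kz_k\bar\nu^k]$.
\end{proof}

\section{Limit sets of maximal dimension}\label{sec:max}

We now prove Theorem~\ref{thm:B}. This section is independent of \S\S\ref{sec:sequences}--\ref{sec:limits}. Fix $S$, write $\xi=\xi(S)$, and fix $1\le m\le\xi$.

Embed $\ML(S)$ in a Euclidean space by intersection numbers with a finite filling set of curves \cite{FLP}, and let $\|\cdot\|$ be the sum norm. Sums of disjoint laminations are then vector sums. Write $\hat\mu=\mu/\|\mu\|$, and identify $\PML(S)$ with the laminations of norm one. Fix a metric $d$ on the Thurston compactification.

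Fix also a minimal filling measured lamination $\eta$. When $i(\lambda,\eta)>0$, let $G(\lambda)\in\Teich(S)$ be the Riemann surface underlying the pair $(\lambda,\eta)$. The map $G$ is continuous, and $t\mapsto G(e^{2t}\lambda)$ is a Teichm\"uller ray.

\subsection{Pants decompositions}
The first lemma is Masur's estimate \cite{Mas}, in a form that is uniform in the weights.

\begin{lem}\label{lem:strebel}
Let $\gamma_1,\dots,\gamma_\xi$ be a pants decomposition and $\delta$ a curve. Uniformly for $w_1,\dots,w_\xi\ge1$,
\[
\ell_{G(\sum w_j\gamma_j)}(\delta)=2\sum_ji(\delta,\gamma_j)\log w_j+O(1).
\]
\end{lem}

\begin{proof}
The flat surface is a union of vertical cylinders, of widths $w_j$ and circumferences $i(\gamma_j,\eta)$. By uniqueness, it is obtained from the one with all $w_j=1$ by stretching the cylinders horizontally. Hence $\ell(\gamma_j)=O(1/w_j)$, and the collars give the lower bound.

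Let $U$ be the set of points at horizontal distance less than $1/2$ from the boundaries of the cylinders. It does not depend on the $w_j$. Represent $\delta$ by fixed arcs in $U$, together with $i(\delta,\gamma_j)$ horizontal segments in the $j$th cylinder that end at distance $1/4$ from its boundary. The arcs have bounded length in the hyperbolic metric of $U$. Each segment has length at most $2\log w_j+O(1)$ by \S\ref{sec:hyp}.
\end{proof}

For an ordered pants decomposition $P=(\gamma_1,\dots,\gamma_\xi)$, let $W_j$ be the component containing $\gamma_j$ of the complement of the other curves. It is a one-holed torus or a four-holed sphere. Call $P$ \emph{connected} if for each $j\ge2$ some earlier curve lies in $\partial W_j$. Every pants decomposition has a connected ordering, and mapping classes preserve connectedness. The product used in the next proof is modeled on \cite[\S7]{BLMR}.

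\begin{lem}\label{lem:triangular}
If $P$ is connected, there is a mapping class $F$ such that the curves $\beta_j=F(\gamma_j)$ have the following properties. The curve $\beta_1$ crosses every $\gamma_l$. The least index $l(j)$ for which $\beta_j$ crosses $\gamma_{l(j)}$ equals $j$ when $j\le m$, and is at most $m$ when $j>m$.
\end{lem}

\begin{proof}
We choose mapping classes $f_j$ supported in $W_j$ so that both $f_j(\gamma_j)$ and $\zeta_j=f_j\cdots f_1(\gamma_1)$ cross $\gamma_j$. Note that $f_j$ fixes $\gamma_l$ for $l\ne j$. Let $f_1$ be a Dehn twist in a curve of $W_1$ other than $\gamma_1$. For $j\ge2$, the curve $\zeta_{j-1}$ crosses $\gamma_1,\dots,\gamma_{j-1}$, and so has an essential arc in $W_j$. Choose a curve in $W_j$ crossing both this arc and $\gamma_j$. By \eqref{eq:twist}, a high power of the twist in that curve serves as $f_j$.

Put $F=f_\xi\cdots f_1$, so that $\beta_j=f_\xi\cdots f_j(\gamma_j)$. Then $\beta_j$ is disjoint from $\gamma_l$ for $l<j$. Also $i(\beta_j,\gamma_j)=i(f_j(\gamma_j),\gamma_j)>0$ and $i(\beta_1,\gamma_l)=i(\zeta_l,\gamma_l)>0$.

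It remains to adjust the $\beta_j$ with $j>m$. Each lies in a component $Y$ of the complement of $\beta_1\cup\dots\cup\beta_m$. Some $\beta_l$ with $l\le m$ lies in $\partial Y$, so $\gamma_l$ has an essential arc in $Y$. Compose $F$ with a high power of a pseudo-Anosov map of each such $Y$. This fixes $\beta_1,\dots,\beta_m$, and makes every $\beta_j$ in $Y$ cross that arc.
\end{proof}

\subsection{The inductive step}
Let $\Delta(P)$ be the simplex spanned by $\hat\gamma_1,\dots,\hat\gamma_\xi$.

\begin{prop}\label{prop:step}
Let $P$ be connected, and let $\mathcal V$ be an open neighborhood of $\hat\gamma_1$ in $\PML(S)$ on which $i(\cdot,\eta)>0$. Let $z$ be a point of the standard simplex with $m$ vertices, $\alpha$ a curve, and $\epsilon>0$. There are a connected $P'=(\gamma_1',\dots,\gamma'_\xi)$ and an open neighborhood $\mathcal V'$ of $\hat\gamma_1'$, with closure in $\mathcal V$, such that:
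\begin{enumerate}
\item $\|\hat\gamma_j'-\hat\gamma_j\|<\epsilon$ for $j\le m$, and every $\hat\gamma_j'$ is within $\epsilon$ of one of $\hat\gamma_1,\dots,\hat\gamma_m$;
\item $i(\lambda,\alpha)>0$ for all $\lambda\in\mathcal V'$;
\item for each $\lambda\in\mathcal V'$ there is $s>1/\epsilon$ with $d\bigl(G(s\lambda),\sum_{j\le m}z_j\hat\gamma_j\bigr)<\epsilon$;
\item if $\lambda\in\mathcal V'$, $\mu\in\PML(S)$ and $i(\lambda,\mu)=0$, then $\mu$ is within $\epsilon$ of $\Delta(P)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $z'$ in the interior of the standard simplex with $\xi$ vertices, very close to $(z,0,\dots,0)$. Apply to $P$ a mapping class supported in $W_j$ that moves $\gamma_j$, followed by a high power of $\mathcal D_{\gamma_j}$. This changes only $\gamma_j$. By \eqref{eq:twist}, it makes $\|\gamma_j\|$ as large as we like while moving $\hat\gamma_j$ as little as we like. Do this for $j=1,\dots,\xi$ in turn. After decreasing $\epsilon$, we may thus assume that $\alpha\notin P$ and that the numbers $t_j=z'_j/\|\gamma_j\|$ satisfy
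\[
t_1>t_2>\dots>t_\xi>0.
\]

Put $\lambda_N=\sum_je^{Nt_j}\gamma_j$. By Lemma~\ref{lem:strebel}, as $N\to\infty$,
\[
G(\lambda_N)\to\Bigl[\sum_jt_j\gamma_j\Bigr]=\Bigl[\sum_jz'_j\hat\gamma_j\Bigr].
\]
Take the curves $\beta_j$ of Lemma~\ref{lem:triangular}, and put
\[
\lambda_{N,j}=\sum_le^{Nt_l}\frac{i(\beta_j,\gamma_l)}{i(\beta_1,\gamma_l)}\,\gamma_l .
\]
Then $\lambda_{N,1}=\lambda_N$, and $\hat\lambda_{N,j}\to\hat\gamma_{l(j)}$ as $N\to\infty$.

Fix $N$ large, so that in particular $\hat\lambda_N\in\mathcal V$ and $\|\lambda_N\|>1/\epsilon$. Condition (3) holds for $\lambda=\hat\lambda_N$ with $s=\|\lambda_N\|$. Condition (2) holds for it because $\alpha\notin P$. Condition (4) holds for it because a lamination disjoint from a pants decomposition is supported on that decomposition. By continuity of $G$ and $i$, and compactness of $\PML(S)$, all three conditions hold on a small neighborhood $\mathcal V'$ of $\hat\lambda_N$.

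Finally, let $P'$ be the image of $(\beta_1,\dots,\beta_\xi)$ under $\prod_l\mathcal D_{\gamma_l}^{n_l}$, where $n_l=\lfloor ke^{Nt_l}/i(\beta_1,\gamma_l)\rfloor$. By \eqref{eq:twist}, $\gamma_j'/k\to\lambda_{N,j}$ as $k\to\infty$. For large $k$ we get both $\hat\gamma_1'\in\mathcal V'$ and (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
List all curves as $\alpha_0,\alpha_1,\dots$. Choose points $z^n$ accumulating on the whole standard simplex with $m$ vertices, and positive numbers $\epsilon_n$ with finite sum. Start with any connected $P_0$ and a suitable $\mathcal V_0$. Obtain $(P_{n+1},\mathcal V_{n+1})$ from $(P_n,\mathcal V_n)$ by Proposition~\ref{prop:step}, applied with $z^n$, $\alpha_n$ and $\epsilon_n$.

By (1), the first $m$ normalized curves of $P_n$ converge to measured laminations $\bar\nu^1,\dots,\bar\nu^m$, whose pairwise intersection numbers vanish. The curves of $P_0$ are linearly independent. So if $\sum\epsilon_n$ is small enough, the $\bar\nu^j$ are linearly independent too.

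The point $\bar\nu^1$ lies in every $\mathcal V_n$. By (2), its support $\nu$ is minimal and filling, so all the $\bar\nu^j$ are measures on $\nu$. By (1), the sets $\Delta(P_n)$ converge to the simplex spanned by the $\bar\nu^j$. By (4), $\Delta(\nu)$ is contained in this simplex, and hence equals it. Thus $\nu$ has exactly $m$ ergodic measures up to scale.

By (3), the ray $r(t)=G(e^{2t}\bar\nu^1)$ accumulates at every point of $\Delta(\nu)$. Proposition~\ref{prop:upper} gives $\Lambda(r)=\Delta(\nu)$. It also shows that no limit set has dimension greater than $\xi-1$.
\end{proof}

\end{document}
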